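# Cover times for geodesics in negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the time that a random geodesic on a closed negatively curved manifold needs to come within distance $\epsilon$ of every point. After a centring and scaling that depend only on the dimension and the volume, this time converges to a Gumbel distribution. The last uncovered regions form a Poisson process and are shaped like typical cells of a Poisson hyperplane tessellation. On hyperbolic manifolds, the same law gives the proportion of closed geodesics that are $\epsilon$-dense.

## 1 Introduction

The time that random objects take to cover a space has a long history in probability. For independent small convex sets, Janson [13] proved a Gumbel law with a $\log\log$ term in the centring. Hall [11] showed that the vacant regions resemble cells of a Poisson hyperplane tessellation. Belius [3] obtained the Gumbel law for random walk on the discrete torus in dimension at least three. For Brownian motion, Dembo, Peres and Rosen [6] found the leading order on closed manifolds of dimension at least three, and Dembo, Rosen and Zeitouni [7] recently proved a limit law on the two-dimensional torus. Broman and Mussini [4] covered sets by a Poisson process of infinite cylinders and proved tightness of the centred cover time.

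Much less is known when the covering object is one orbit of a deterministic system. Jurga and Todd [14] estimated expected cover times for interval maps. For geodesics, Maucourant [18] treated a single shrinking target. Athreya, Lalley, Sapir and Wroten [1] and Pène and Saussol [20] showed that a long random geodesic on a negatively curved surface looks like a Poisson line process near a given point. These local limits do not reach the cover time, at which a given $\epsilon$-ball is missed with probability only about $\epsilon^d$. On the geometric side, Basmajian, Parlier and Souto [2] constructed $\epsilon$-dense closed geodesics of length $O(\epsilon^{-1}\log\epsilon^{-1})$ on closed hyperbolic surfaces. To our knowledge, neither a limit law nor the leading constant has been established for the cover time of a geodesic flow. We determine both.

Throughout, $M$ is a smooth closed connected Riemannian manifold of dimension $d\ge2$ with negative sectional curvature. Its volume measure is $m$, and $V=m(M)$. Let $\mu$ be the Liouville probability measure on the unit tangent bundle $SM$, and let $\gamma_v$ be the geodesic with initial vector $v$. The *uncovered set* and the *cover time* are
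$$U(r,t)=\{x\in M:\operatorname{dist}(x,\gamma_v[0,t])>r\},\qquad \mathcal T_\epsilon=\inf\{t:U(\epsilon,t)=\emptyset\}.$$
With $\kappa_d$ the volume of the unit ball in $\mathbb R^d$, put
$$\lambda=\frac{\kappa_{d-1}\epsilon^{d-1}}V,\qquad K_d=\kappa_d\Big(\frac{(d-1)\kappa_{d-1}}{2\kappa_d}\Big)^d,$$
$$t_\epsilon(z)=\lambda^{-1}\Big(d\log\frac1\epsilon+d\log\log\frac1\epsilon+\log(K_dV)+z\Big).$$

Our main result is the following.

**Theorem 1.1.** *If the law of $v$ is absolutely continuous with respect to $\mu$, then for every $z\in\mathbb R$,*
$$\lim_{\epsilon\to0}\mathbb P(\mathcal T_\epsilon\le t_\epsilon(z))=\exp(-e^{-z}).$$

**Remark.** The curvature need not be constant, and it does not enter the formula. We have $K_2=1/\pi$ and $K_3=9\pi/16$.

The second result describes what remains to be covered. It uses the scales
$$L=d\log\frac1\epsilon,\qquad \rho=\frac{\epsilon}{(d-1)L},\qquad \ell=\epsilon e^{\sqrt L}.$$
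Call a subset of $M$ *good* if no two of its points have distance in $(\rho\sqrt L,\ell]$. A good set splits into finitely many *islands* of diameter at most $\rho\sqrt L$, whose points are more than $\ell$ away from the other islands. For $x\in U$, let $U^x\subset\mathbb R^d$ be the part of $U$ within distance $\rho\sqrt L$ of $x$, read in normal coordinates at $x$ and magnified by $1/\rho$. Let $\mathbf Q$ be the law of the typical Poisson hyperplane cell, seen from a uniform point in it. Section 2 gives the precise definitions.

**Theorem 1.2.** *Let $v$ have law $\mu$ and let $U=U(\epsilon,t_\epsilon(z))$. With probability tending to one, $U$ is good. Choose independently a uniform point $x_I$ in each island $I$. Then $\{(x_I,U^{x_I})\}$ converges in distribution to a Poisson process with intensity $e^{-z}V^{-1}m\otimes\mathbf Q$.*

Our third result concerns closed geodesics.

**Theorem 1.3.** *Suppose that $M$ has constant curvature $-1$. Choose $\gamma$ uniformly among the oriented primitive closed geodesics of length at most $t_\epsilon(z)$. The probability that $\gamma$ passes within distance $\epsilon$ of every point tends to $\exp(-e^{-z})$. The conclusion of Theorem 1.2 also holds for $U=\{x:\operatorname{dist}(x,\gamma)>\epsilon\}$.*

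**Remark.** On a hyperbolic surface, it follows that almost all closed geodesics of length at most $C\epsilon^{-1}\log\epsilon^{-1}$ are $\epsilon$-dense if $C>V$. This strengthens the existence result of [2]. We make no claim about the shortest $\epsilon$-dense closed geodesic.

We also record two companions to Theorem 1.1.

**Theorem 1.4.** *For $\mu$-almost every $v$, we have $\epsilon^{d-1}\mathcal T_\epsilon/\log(1/\epsilon)\to dV/\kappa_{d-1}$. Moreover, $\int\mathcal T_\epsilon\,d\mu=t_\epsilon(0.577\ldots)+o(\epsilon^{1-d})$, where $0.577\ldots$ is Euler's constant.*

The idea behind the proofs comes from Broman and Mussini [4]. If the radius of the tube is reduced by $\eta\rho$, every uncovered point grows into an uncovered ball of radius $\eta\rho$. The probability that a given point is uncovered changes only by a factor close to $e^\eta$. Questions about all points of $M$ therefore reduce to questions about finitely many. As in [3, 4], the uncovered set then consists of small distant islands, and we obtain the exact constant by letting $\eta\to0$.

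What a geodesic lacks is independence. We replace it by an estimate for the probability of avoiding finitely many balls, with small *relative* error, uniformly in their positions.

Section 2 contains definitions and known facts, and Section 3 gives two estimates for the flow. The avoidance estimate is proved in Section 4 and turned into Theorem 1.2 in Section 5. Section 6 proves Theorems 1.1 and 1.4, Section 7 proves Theorem 1.3, and Section 8 gives examples.

The positive constants $c,C$ may change between occurrences. They depend on $M$ and on parameters that have been fixed, but never on $\epsilon$, which is assumed small. We write $\omega=\epsilon/\ell=e^{-\sqrt L}$. Any fixed positive power of $\epsilon$ is $o(\omega)$.

## 2 Model and definitions

### 2.1 The geodesic flow

Let $\phi_t$ be the geodesic flow and $\sigma_p$ the uniform probability measure on $S_pM$. The measure $\mu=V^{-1}\int\sigma_p\,m(dp)$ is invariant under $\phi_t$. We also write $\operatorname{dist}$ for the Sasaki distance on $SM$ and for distances in the universal cover $\widetilde M$. The following facts hold for some $\alpha\in(0,1)$.

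**(G1) Exponential mixing** (Dolgopyat [8] for surfaces, Liverani [16] in general). For $\alpha$-Hölder functions $f,g$ and $t\ge0$,
$$|\operatorname{Cov}_\mu(g,f\circ\phi_t)|\le C\|g\|_\alpha\|f\|_\alpha e^{-ct}.$$

**(G2) Local product structure** (see [19, Chapters 2, 3 and 7]). The space $SM$ is covered by finitely many charts with coordinates $(\xi^-,\xi^+,\xi^0)$ in an open box of $\mathbb R^{d-1}\times\mathbb R^{d-1}\times\mathbb R$. These are the two ideal endpoints of a lifted geodesic and a time parameter. The charts and their inverses are $\alpha$-Hölder. In each chart, $\mu$ has an $\alpha$-Hölder density $W$ with respect to a finite product measure $\nu=\nu^-\otimes\nu^+\otimes\mathrm{Leb}$. If $v,w$ have the same coordinate $\xi^-$, then $\operatorname{dist}(\phi_sv,\phi_sw)\le C\operatorname{dist}(v,w)$ for all $s\le0$. If they have the same $\xi^+$, this holds for all $s\ge0$.

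**(G3) Horospheres and comparison** (see [15, 19]). The trace $\varphi(v)$ of the shape operator of the unstable horosphere of $v$ is $\alpha$-Hölder. If two geodesics $\gamma_v,\gamma_w$ in $\widetilde M$ start at the same point and are within distance $2$ at time $t\ge1$, then $\operatorname{dist}(\phi_sv,\phi_sw)\le Ce^{-c(t-s)}$ for $0\le s\le t$.

Let $B_s$ be the closed ball of radius $s$ about $0$ in $\mathbb R^d$. Fix normal coordinates $\Phi_x:\mathbb R^d\to M$ at each $x$, with a Borel choice of frames. On $B_s$, the metric tensor is $I+O(s^2)$ and the Christoffel symbols are $O(s)$, uniformly in $x$. In this notation,
$$U^x=\{y\in B_{\sqrt L}:\Phi_x(\rho y)\in U\}.$$

### 2.2 Hyperplane cells and shadows

Let $\sigma$ be the uniform probability measure on $S^{d-1}$. Take a Poisson process $\{(\theta_i,s_i)\}$ on $S^{d-1}\times(0,\infty)$ with intensity $\sigma\otimes\mathrm{Leb}$, and put
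$$Z=\{y:\langle y,\theta_i\rangle<s_i\text{ for all }i\}.$$
For a finite set $S\ni0$,
$$\mathbb P(S\subset Z)=e^{-h(S)},\qquad h(S)=\int\max_{y\in S}\langle y,\theta\rangle\,\sigma(d\theta).\tag{2.1}$$
The bounded set $Z$ is the zero cell of a stationary isotropic Poisson hyperplane tessellation of intensity $1/2$. By [21, Sections 10.3 and 10.4], the mean number of cells per unit volume is
$$n_d=\mathbb E\frac1{|Z|}=\kappa_d\Big(\frac{\kappa_{d-1}}{2d\kappa_d}\Big)^d,$$
where $|\cdot|$ denotes Lebesgue measure. Consequently
$$\lambda t_\epsilon(z)=\log(n_dV\rho^{-d})+z.\tag{2.2}$$
Let $\mathcal S$ be the space of Borel subsets of $\mathbb R^d$ of finite volume, modulo null sets, with the metric $|A\triangle A'|$. The law in Theorem 1.2 is $\mathbf Q(\cdot)=n_d^{-1}\mathbb E[\mathbf 1_{Z\in\cdot}/|Z|]$ on $\mathcal S$.

For a finite nonempty $S\subset\mathbb R^d$, define the mean shadow
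$$w(S,r)=\frac1{\kappa_{d-1}}\int|\Pi_\theta(S+B_r)|\,\sigma(d\theta),$$
where $\Pi_\theta$ is the projection onto $\theta^\perp$. Thus $w(\{0\},r)=r^{d-1}$ and $w(S,r)=r^{d-1}w(S/r,1)$.

**Lemma 2.1.**

a) *For fixed $S\ni0$, $w(sS,1)=1+(d-1)s\,h(S)+O(s^2)$ as $s\downarrow0$.*

b) *$w(S,1)\ge1+c\min(\operatorname{diam}S,1)$.*

c) *For $r\le r'$, $0\le w(S,r')-w(S,r)\le\#S\,(r'^{\,d-1}-r^{d-1})$.*

**Proof.** For small $s$, the set $\Pi_\theta(sS+B_1)$ is star-shaped about $0$. Its radial function in the direction $e\in\theta^\perp$ is $1+s\max_{y\in S}\langle y,e\rangle+O(s^2)$. Its volume is $\kappa_{d-1}$ times the average of the $(d-1)$-th power of this function. A uniform direction in a uniform hyperplane has law $\sigma$, so a) follows.

Two unit balls in $\mathbb R^{d-1}$ with centres at distance $s$ have a union of volume at least $\kappa_{d-1}+c\min(s,1)$. Since $|\Pi_\theta y|\ge|y|/2$ with probability at least $c$, we get b). Part c) follows by adding the increments of the individual balls. ∎

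## 3 Preliminary results concerning the geodesic flow

We first extend (G1) to functions of arbitrarily long pieces of orbit. Call a Borel function $g:SM\to[0,1]$ *backward $H$-regular* if
$$|g(v)-g(w)|\le H\sup_{s\le0}\operatorname{dist}(\phi_sv,\phi_sw)^\alpha\quad\text{for all }v,w.$$
Define *forward $H$-regular* in the same way, with $s\ge0$. A $[0,1]$-valued Lipschitz function of $\operatorname{dist}(S,\gamma_v[s_1,s_2])$ with $s_2\le0$ is backward regular, with a constant that does not depend on the length of the arc. The next lemma is of a standard type, and we prove the form that we need.

**Lemma 3.1.** *Let $H\ge1$. If $g$ is backward and $f$ is forward $H$-regular, then $|\operatorname{Cov}_\mu(g,f\circ\phi_t)|\le CHe^{-ct}$ for $t\ge0$.*

**Proof.** Put $F=f\circ\phi_t-\mu(f)$. Fix a smooth partition of unity subordinate to the charts of (G2), and let $\chi$ be one of its members. In the corresponding chart, take the partition of unity by products $\psi_i$ of one-dimensional tent functions of small mesh $\delta$. We keep the $O(\delta^{1-2d})$ functions whose supports meet that of $\chi$.

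Let $\xi_i$ be the centre of the support of $\psi_i$. On this support, (G2) gives
$$\chi W=(\chi W)(\xi_i)+O(\delta^\alpha),$$
$$g=g(\xi^-,\xi_i^+,\xi_i^0)+O(H\delta^{\alpha^2}),\qquad F=F(\xi_i^-,\xi^+,\xi_i^0)+O(H\delta^{\alpha^2}).$$
The main terms for $g$ and $F$ depend on different coordinates, and $\psi_i\nu$ is a product measure. By Fubini's theorem there is $\bar g_i\in[0,1]$ such that
$$\int\chi\psi_igF\,d\mu=\bar g_i\int\chi\psi_iF\,d\mu+O(H\delta^{\alpha^2})\,\nu(\psi_i).$$
Summing over $i$ and over the charts, we obtain
$$|\operatorname{Cov}_\mu(g,f\circ\phi_t)|\le CH\delta^{\alpha^2}+\sum_j|\operatorname{Cov}_\mu(g_j,f\circ\phi_t)|.$$
Here the $g_j$ are the $O(\delta^{1-2d})$ functions $\chi\psi_i$, and $\|g_j\|_\alpha\le C/\delta$. In particular they are backward $(C/\delta)$-regular.

Apply the same argument to each term, with time reversed and with mesh $\delta'$. This replaces $f$ by $O(\delta'^{\,1-2d})$ functions of Hölder norm at most $C/\delta'$. Now (G1) applies, and the total is at most
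$$CH\big(\delta^{\alpha^2}+\delta^{-2d}\delta'^{\,\alpha^2}+(\delta\delta')^{-2d}e^{-ct}\big).$$
Take $\delta'=\delta^{(2d+1)/\alpha^2}$ and $\delta=e^{-c't}$ with $c'$ small. This proves the claim for large $t$, and for bounded $t$ it is trivial. ∎

Mixing gives no control over quick returns to a small ball. The next lemma does, and it has no exceptional points.

**Lemma 3.2.** *For all $p\in M$, all Borel sets $E\subset M$ and all $0<s_0\le1\le G$,*
$$\int_{s_0}^G\sigma_p(\gamma_v(s)\in E)\,ds\le C(s_0^{1-d}+G)\,m(E).$$

**Proof.** In polar coordinates about a lift of $p$, write the volume of $\widetilde M$ as $J(y)\,ds\,\sigma_p(dv)$, where $y=\gamma_v(s)$. It suffices to show, for each $x\in M$, that the sum of $1/J(y)$ over the lifts $y$ of $x$ with $s_0\le\operatorname{dist}(p,y)\le G$ is at most $C(s_0^{1-d}+G)$. Since $J\ge cs^{d-1}$, the boundedly many lifts within distance $3$ of $p$ contribute at most $Cs_0^{1-d}$.

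Along $\gamma_v$, let $A$ and $A_\infty$ be the shape operators of the sphere about $p$ and of the unstable horosphere. They solve the same Riccati equation, and both are at least $cI$. Their difference $D$ satisfies $D'=-AD-DA_\infty$, so $\|D(s)\|\le Ce^{-cs}$ for $s\ge1$. As $\partial_s\log J=\operatorname{tr}A$, we get
$$\log J(\gamma_v(s))=\int_0^s\varphi(\phi_uv)\,du+O(1),\qquad s\ge1.$$
By (G3), it follows that $J(y')\le CJ(y)$ whenever $\operatorname{dist}(p,y)\ge3$ and $\operatorname{dist}(y,y')\le1$. The balls of a fixed small radius about the lifts of $x$ are disjoint. The remaining lifts therefore contribute at most
$$C\int_{B(p,G+1)}J^{-1}\,dm=C(G+1).\qquad∎$$

## 4 The avoidance estimate

Fix $k$, and let $S\subset M$ be nonempty with at most $k$ points. Join points of $S$ at distance at most $\ell$, and call the connected components $S_i$ the *groups* of $S$. Choose any $x_i\in S_i$. Regard $S_i$ as a subset of $B_{k\ell}$ through $\Phi_{x_i}$, and set
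$$\Lambda=\Lambda(S,r)=\frac{\kappa_{d-1}}V\sum_iw(S_i,r).$$
For $r$ of order $\epsilon$, this is of order $\epsilon^{d-1}$.

We cut time into steps of length $\tau=\sqrt\epsilon$ and put
$$D_j=\operatorname{dist}\big(S,\gamma_v[j\tau,(j+1)\tau]\big),\qquad A_j=\{D_j\le r\},\qquad q=\mu(A_0).$$

**Lemma 4.1.** *Let $r\in[\epsilon/3,2\epsilon]$. Uniformly in $S$ and $r$:*

a) *$q=(1+O(\omega))\tau\Lambda$.*

b) *If $g=O(L/\tau)$, then $\mu(A_0\cap(A_1\cup\dots\cup A_g))\le C\omega q$.*

**Proof.** Say that the geodesic *hits* at time $s$ if $\operatorname{dist}(\gamma_v(s),S)\le r$. It then spends the interval $[s,s+\epsilon]$ in the $3\epsilon$-neighbourhood $E$ of $S$, and $m(E)\le C\epsilon^d$. By Markov's inequality, for any interval of length $s\ge\epsilon$,
$$\mu(\text{a hit in this interval})\le Cs\epsilon^{d-1}.\tag{4.1}$$

Let $1\le G=O(L)$. Let $R$ be the event that there is a hit in $[0,\tau]$ and another hit between $\ell/2$ and $G$ time units later. By Markov's inequality, invariance of $\mu$ and Lemma 3.2,
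$$\begin{aligned}\mu(R)&\le\epsilon^{-2}\int_0^{\tau+\epsilon}\!\!\int_{\ell/4}^{G+1}\mu\big(\gamma_v(s)\in E,\ \gamma_v(s+s')\in E\big)\,ds'\,ds\\&\le C\tau\epsilon^{2d-2}(\ell^{1-d}+G)\le C\omega\tau\epsilon^{d-1}.\end{aligned}\tag{4.2}$$

Suppose first that $S$ is a single group, and use its normal coordinates. Only vectors based in $B_{2\tau}$ matter. Describe such a vector by its base point $y$ and its Euclidean direction $\theta$. Then $\mu$ has density $(1+O(\tau^2))/V$ with respect to $dy\,\sigma(d\theta)$, and
$$\gamma_v(s)=y+s\theta+O(\tau^3),\qquad 0\le s\le\tau.$$
Since $\tau^3=\epsilon\tau$, the event $A_0$ lies between the two events that the segment $y+[0,\tau]\theta$ meets $F_\pm=S+B_{r(1\pm C\tau)}$. For fixed $\theta$, the set of such $y$ has volume between $\tau|\Pi_\theta F_\pm|$ and $(\tau+\operatorname{diam}F_\pm)|\Pi_\theta F_\pm|$. We have $\ell/\tau\le\omega$, so Lemma 2.1 c) gives a) for one group.

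Hitting two different groups in $[0,\tau]$ implies $R$. Hence (4.2) gives a) in general.

On the event in b), either there is a hit in $[\tau-\ell,\tau]$, or $R$ occurs with $G=(g+1)\tau+1$. Thus b) follows from (4.1), (4.2) and a). ∎

We pass from one step to many by a recursion of the kind used for hitting time statistics [10, 12]. Its errors have to be kept below any prescribed power of $\epsilon$.

**Proposition 4.2.** *Fix $k$. Uniformly for $\#S\le k$, $r\in[\epsilon/2,3\epsilon/2]$ and $0\le t\le kL/\lambda$,*
$$\mu(S\subset U(r,t))=(1+O(L\omega))\,e^{-t\Lambda(S,r)}.$$

**Proof.** Put $p_n=\mu(A_1^c\cap\dots\cap A_n^c)$, with $p_n=1$ for $n\le0$. We only need $n\le kL/(\lambda\tau)+1$, which is less than $\epsilon^{-d}$. For these $n$, Lemma 4.1 a) gives $nq\le CL$. Hence $(1-3q)^n\ge\epsilon^{N_0}$ for some $N_0=N_0(k,M)$. Set $N=N_0+d+1$ and $\delta=\epsilon^{N+d+3}$.

*Choice of radius.* By the pigeonhole principle, each of the intervals $[r-\epsilon^2,r]$ and $[r,r+\epsilon^2]$ contains a point $r'$ with
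$$\mu(r'<D_0\le r'+\delta)\le2\delta\epsilon^{-2}.\tag{4.3}$$
By monotonicity in $r$ and Lemma 2.1 c), it suffices to treat these two radii. We may therefore assume (4.3) for $r$ itself.

*Decoupling.* Let $g=\lceil C_0L/\tau\rceil$, where $C_0$ is a large constant. Put
$$B=A_0\cap(A_1\cup\dots\cup A_g),\qquad E_i=\bigcap_{i<j\le n}A_j^c.$$
Each of the events $A_0,B,E_g,E_{2g}$ is either the whole space or of the form $\{D\le r\}$ or $\{D>r\}$. Here $D$ is built by maxima and minima from at most $\epsilon^{-d}$ of the variables $D_j$.

Replace its indicator by a function of $D$ that is linear on $[r,r+\delta]$ and unchanged elsewhere. By (4.3), the error in $L^1(\mu)$ is at most $2\delta\epsilon^{-d-2}=2\epsilon^{N+1}$. After a time shift, the new functions are backward or forward $(C/\delta)$-regular.

The events $A_0$ and $E_g$ involve times separated by $g\tau\ge C_0L$, and so do $B$ and $E_{2g}$. For $C_0$ large, Lemma 3.1 gives
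$$\mu(A_0\cap E_g)=qp_{n-g}+O(\epsilon^N),\qquad\mu(B\cap E_{2g})=\mu(B)p_{n-2g}+O(\epsilon^N).$$

*Recursion.* By invariance, $p_n-p_{n+1}=\mu(A_0\cap E_0)$. Also
$$(A_0\cap E_g)\setminus(B\cap E_{2g})\subset A_0\cap E_0\subset A_0\cap E_g.$$
Together with Lemma 4.1 b), this yields
$$p_n-p_{n+1}=qp_{n-g}+O(\omega qp_{n-2g})+O(\epsilon^N).\tag{4.4}$$

Assume inductively that $p_j-p_{j+1}\le3qp_j$ for all $j<n$. Then $p_n\ge\epsilon^{N_0}$, so $\epsilon^N\le\omega qp_n$. Since $gq=O(L\epsilon^{d-1})$, we also have
$$p_n\le p_{n-g}\le p_{n-2g}\le(1-3q)^{-2g}p_n=(1+O(\omega))p_n.$$
Thus (4.4) becomes $p_n-p_{n+1}=(1+O(\omega))qp_n$, and the induction continues.

We conclude that $p_n=\exp(-(1+O(\omega))n\tau\Lambda)$. The desired probability lies between $p_{\lceil t/\tau\rceil}$ and $p_{\lfloor t/\tau\rfloor}$, and $t\Lambda=O(L)$. ∎

## 5 The island theorem and proof of Theorem 1.2

This section uses only the avoidance estimate. We state it for general random sets, so that it also applies to closed geodesics.

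Fix $z$ and put $t=t_\epsilon(z)$. Let $X=X_\epsilon$ be a random compact subset of $M$, and set
$$U_\eta=\{x:\operatorname{dist}(x,X)>\epsilon-\eta\rho\},\qquad0\le\eta\le2.$$
The triangle inequality gives our form of the singular covering device of [4]:
$$x\in U_\eta\ \Longrightarrow\ B(x,\eta'\rho)\subset U_{\eta+\eta'}.\tag{5.1}$$
We assume that for every $k$, uniformly in $\#S\le k$ and $\eta$,
$$\mathbb P(S\subset U_\eta)=(1+o(1))\exp\big(-t\Lambda(S,\epsilon-\eta\rho)\big).\tag{5.2}$$

A *test function* is a Borel function $f:M\times\mathcal S\to[0,1]$ that is continuous in its second argument. For $b\ge0$, put
$$\mathcal I_b(f)=\frac1{n_dV}\int_M\mathbb E\,\frac{f(x,Z)}{\max(|Z|,b)}\,m(dx).$$
Then $\mathcal I_0(1)=1$, and $\mathcal I_b(f)\uparrow\mathcal I_0(f)$ as $b\downarrow0$. Let $\mathcal G$ be the event that $U_1$ is good. On $\mathcal G$, every $U_\eta$ with $\eta\le1$ is good.

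**Theorem 5.1.** *Assume (5.2). Then $\mathbb P(\mathcal G)\to1$. Moreover, for every test function $f$,*
$$\mathbb E\Big[\prod_I\big(1-\bar f(I)\big);\mathcal G\Big]\to\exp\big(-e^{-z}\mathcal I_0(f)\big),$$
*where $I$ runs over the islands of $U_0$ and $\bar f(I)=m(I)^{-1}\int_If(x,U_0^x)\,m(dx)$.*

We prepare the proof with two lemmas. By (2.2),
$$p:=e^{-\lambda t}=\frac{e^{-z}\rho^d}{n_dV}.$$
We have $\lambda t/L\to1$ and $(1-\eta\rho/\epsilon)^{d-1}=1-\eta/L+O(L^{-2})$. Hence (5.2) and Lemma 2.1 b) give
$$\mathbb P(S\subset U_2)\le C\prod_{\text{groups }S_i}p\,\exp\big(-c\min(\rho^{-1}\operatorname{diam}S_i,\,L)\big).\tag{5.3}$$
Now fix distinct points $x_1,\dots,x_k\in M$ and finite sets $S_i\subset\mathbb R^d$ containing $0$. Lemma 2.1 a) gives in the same way
$$\mathbb P\Big(\bigcup_i\Phi_{x_i}(\rho S_i)\subset U_\eta\Big)=(1+o(1))\prod_ip\,e^{\eta-h(S_i)}.\tag{5.4}$$

**Lemma 5.2.** *Every moment of $\rho^{-d}m(U_2)$ is bounded as $\epsilon\to0$, and $\mathbb P(\mathcal G)\to1$.*

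**Proof.** Write the $k$-th moment as an integral over $M^k$, and split it according to the partition of the $k$ points into groups. Note that $\ell/\rho=e^{o(L)}$. By (5.3), a group of $j$ points contributes a factor of at most
$$Cp\rho^{-d}\big(1+(\ell/\rho)^{d(j-1)}e^{-cL}\big)\le C.$$
This proves the first claim.

Suppose that $U_1$ is not good. By (5.1), the pairs in $U_2\times U_2$ with distance in $[\rho(\sqrt L-2),\ell+2\rho]$ then have measure at least $c\rho^{2d}$. By (5.3), their expected measure is at most
$$C\rho^{2d}\big(e^{-c\sqrt L}+(\ell/\rho)^de^{-cL}+\ell^d\big)=o(\rho^{2d}).$$
Markov's inequality proves the second claim. ∎

**Lemma 5.3.** *Fix $\eta$ and distinct points $x_1,\dots,x_k$. Conditionally on $x_1,\dots,x_k\in U_\eta$, the sets $U_\eta^{x_1},\dots,U_\eta^{x_k}$ converge in law in $\mathcal S^k$ to independent copies of $Z$.*

**Proof.** First intersect all sets with a fixed ball $B_R$. Their indicators lie in $\{0\le u\le1\}\subset L^2(B_R)$, which is compact and metrizable in the weak topology. By (5.4), (2.1) and dominated convergence, all joint moments of continuous linear functionals of the indicators converge to those for independent copies of $Z\cap B_R$. By the Stone–Weierstrass theorem, we have convergence in law for the weak topology.

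On indicator functions the weak and norm topologies coincide, because $\|\mathbf 1_A\|_2^2=\langle\mathbf 1_A,1\rangle$. The truncated sets therefore converge in law in $\mathcal S^k$.

Finally, (5.3) and (5.4) bound the conditional expectation of $|U_\eta^{x_i}\setminus B_R|$ by $C\int_{|y|>R}e^{-c|y|}dy$. So we may let $R\to\infty$. ∎

**Proof of Theorem 5.1.** Fix $\eta\in[0,1]$ and $b>0$. Put $m_x=\rho^{-d}m(U_\eta\cap B(x,\rho\sqrt L))$, which equals $(1+o(1))|U_\eta^x|$. Define
$$Y_k(\eta,b,f)=\rho^{-dk}\int\prod_{i=1}^k\frac{\mathbf 1_{U_\eta}(x_i)\,f(x_i,U_\eta^{x_i})}{\max(m_{x_i},b)}\,m(dx_1)\cdots m(dx_k),$$
where the integral is over $k$-tuples with all distances greater than $\ell$.

By (5.3), the expectation of the integrand is at most $Cp^k$. Thus (5.4), Lemma 5.3 and dominated convergence give the limit of $\mathbb EY_k$. Since $Y_k\le(b^{-1}\rho^{-d}m(U_2))^k$, Lemma 5.2 and the Cauchy–Schwarz inequality show that $\mathbb E[Y_k;\mathcal G^c]\to0$. Consequently
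$$\mathbb E[Y_k(\eta,b,f);\mathcal G]\to\big(e^{\eta-z}\mathcal I_b(f)\big)^k.\tag{5.5}$$

On $\mathcal G$, the variable $Y_k$ is the sum of $y(I_1)\cdots y(I_k)$ over ordered $k$-tuples of distinct islands of $U_\eta$, where
$$y(I)=\frac{\int_If(x,U_\eta^x)\,m(dx)}{\max(m(I),b\rho^d)}\in[0,1].$$
By the Bonferroni inequalities, consecutive partial sums of $\sum_k(-1)^kY_k/k!$ enclose $\prod_I(1-y(I))$. For $\eta=0$ we obtain
$$\mathbb E\Big[\prod_I(1-y(I));\mathcal G\Big]\to\exp\big(-e^{-z}\mathcal I_b(f)\big).\tag{5.6}$$

It remains to show that islands of very small volume do not matter. Work on $\mathcal G$, let $N$ be the number of islands of $U_0$, and take $\eta\in(0,1]$. Distinct islands of $U_0$ lie in distinct islands of $U_\eta$. By (5.1), each of the latter has volume at least $b_\eta\rho^d$, where $b_\eta=\kappa_d\eta^d/2$. Hence $N\le Y_1(\eta,b_\eta,1)$. Applying (5.5) and letting $\eta\to0$ gives
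$$\limsup_{\epsilon\to0}\mathbb E[N;\mathcal G]\le e^{-z}.$$
For the islands of $U_0$ we have
$$0\le\prod_I(1-y(I))-\prod_I(1-\bar f(I))\le\sum_I(\bar f(I)-y(I))\le N-Y_1(0,b,1).$$
The expectation of the right side on $\mathcal G$ has upper limit at most $e^{-z}(1-\mathcal I_b(1))$. Letting $b\to0$ in (5.6) completes the proof. ∎

**Proof of Theorem 1.2.** By Proposition 4.2, the set $X=\gamma_v[0,t]$ satisfies (5.2). The product in Theorem 5.1 is the conditional expectation of $\prod_I(1-f(x_I,U^{x_I}))$ given $v$. The limit is the generating functional of the stated Poisson process. Convergence for all continuous $f$ with values in $[0,1]$ gives convergence in distribution. ∎

## 6 Proofs of Theorems 1.1 and 1.4

**Proof of Theorem 1.1.** Let $t=t_\epsilon(z)$ and $F_\epsilon=\{\mathcal T_\epsilon\le t\}=\{U(\epsilon,t)=\emptyset\}$. Theorem 5.1 with $f=1$ gives $\mu(F_\epsilon)\to\exp(-e^{-z})$.

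For other initial laws we use the argument of Eagleson [9] and Zweimüller [22]. Fix $s>0$. The set $\phi_{-s}\{\mathcal T_\epsilon\le t-s\}$ is contained in both $F_\epsilon$ and $\phi_{-s}F_\epsilon$. All three sets have the same limiting measure, because $\lambda s\to0$ and the Gumbel law is continuous. Hence $\mu(F_\epsilon\triangle\phi_{-s}F_\epsilon)\to0$.

Every weak-$*$ limit point of $\mathbf 1_{F_\epsilon}$ in $L^\infty(\mu)$ is therefore invariant under the flow. By ergodicity it is the constant $\exp(-e^{-z})$. Integrating against the density of $v$ proves the theorem. ∎

**Proof of Theorem 1.4.** Put $\zeta_\epsilon=\lambda(\mathcal T_\epsilon-t_\epsilon(0))$. We bound its two tails.

Let $0\le z\le\sqrt L$ and $Y=\rho^{-d}m(U(\epsilon,t_\epsilon(-z)))$. The derivation of (5.3) from Proposition 4.2 is uniform in this range. Treating pairs at distance above and below $\ell$ separately, we get
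$$\mathbb EY=(1+O(L\omega))e^z/n_d,\qquad\mathbb EY^2\le(1+CL\omega)(\mathbb EY)^2+Ce^z.$$
Chebyshev's inequality gives
$$\mu(\zeta_\epsilon\le-z)\le C(e^{-z}+L\omega).\tag{6.1}$$

If $\zeta_\epsilon>z$, then $m(U(\epsilon-\rho,t_\epsilon(z)))\ge c\rho^d$ by (5.1). Proposition 4.2 and Markov's inequality give
$$\mu(\zeta_\epsilon>z)\le C\rho^{-d}e^{-(1-1/L)\lambda t_\epsilon(z)}\le Ce^{-z},\qquad0\le z\le10L.\tag{6.2}$$

Thus $\mu(|\zeta_\epsilon|>\sqrt L)\le CL\omega$, which is summable along $\epsilon_j=e^{-\sqrt j}$. Since $\epsilon_{j+1}/\epsilon_j\to1$ and $\mathcal T_\epsilon$ is monotone in $\epsilon$, the Borel–Cantelli lemma gives the almost sure statement.

For the mean we also need the far tail. Let $t\ge\epsilon^{-4d}$, and cover $M$ by $C\epsilon^{-d}$ balls of radius $\epsilon/2$. If $\mathcal T_\epsilon>t$, then $\gamma_v[0,t]$ misses one of them. For each ball, choose a $(C/\epsilon)$-Lipschitz function $\psi:SM\to[0,1]$ that equals $1$ on vectors based outside the ball and has $\mu(\psi)\le1-c\epsilon^d$. With $n=\lfloor\sqrt t\rfloor$, repeated use of Lemma 3.1 gives
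$$\int\prod_{j<n}\psi\circ\phi_{j\sqrt t}\,d\mu\le(1-c\epsilon^d)^n+Cn^2\epsilon^{-1}e^{-c\sqrt t}.$$
Hence $\mu(\mathcal T_\epsilon>t)\le Ce^{-ct^{1/4}}$.

Combine this with (6.1), (6.2), monotonicity of the tails and the bound $\zeta_\epsilon\ge-2L$. It follows that $\zeta_\epsilon$ is bounded in $L^2(\mu)$. Its mean therefore converges to the mean of the Gumbel law, which is Euler's constant. ∎

## 7 Proof of Theorem 1.3

We sample closed geodesics by closing up orbits that almost return, as in the counting method of Margulis [17]. We then verify (5.2).

Write $M=\Gamma\backslash\mathbb H^d$ and $T=t_\epsilon(z)$. Fix a small $\beta>0$ and put $\chi(v,w)=(\beta-\operatorname{dist}(v,w))_+$, both on $SM$ and on $S\mathbb H^d$. Let $\mathbb P_\beta$ be the probability measure on pairs $(v,t)\in SM\times[T-L,T]$ proportional to
$$e^{(d-1)t}\chi(v,\phi_tv)\,\mu(dv)\,dt.$$
For a lift of $v$, there is a unique $g\in\Gamma$ with $\chi(v,g^{-1}\phi_tv)>0$. Its conjugacy class determines an oriented closed geodesic $\gamma$, of length $l$ say.

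We use two classical facts.

- By the Anosov closing lemma [15], $|l-t|\le C\beta$, and both $v$ and $g^{-1}\phi_tv$ lie within $C\beta$ of vectors tangent to the oriented axis of $g$. Here $C$ does not depend on $\beta$.
- By the prime geodesic theorem [17], the number of oriented primitive closed geodesics of length at most $T$ is asymptotic to $e^{(d-1)T}/((d-1)T)$.

**Lemma 7.1.** *Under $\mathbb P_\beta$, the law of $\gamma$ is within total variation distance $C\beta+o(1)$ of the uniform law in Theorem 1.3. There is also a vector $u$ tangent to $\gamma$, uniformly distributed along $\gamma$ given $\gamma$, such that*
$$\operatorname{dist}(\gamma_v(s),\gamma_u(s))\le Ce^{-\min(s,t-s)},\qquad0\le s\le t.\tag{7.1}$$

**Proof.** Use the upper half-space model, with the axis of $g$ running from $0$ to $\infty$. Then $g$ is dilation by $e^l$ composed with an orthogonal map $O$ of $\mathbb R^{d-1}$.

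Let $v_0$ be the upward unit vector at height $1$ on the axis. Let $\delta_s$ be dilation by $e^s$, let $n_a$ be translation by $a\in\mathbb R^{d-1}$, and let $\iota$ be inversion in the unit sphere. Then
$$[s,a,b]=\delta_s\,n_a\,(\iota n_b\iota)\,v_0$$
defines smooth coordinates on the vectors whose backward endpoint is finite. In these coordinates,
$$\phi_t[s,a,b]=[s+t,e^{-t}a,e^tb],\qquad g[s,a,b]=[s+l,Oa,Ob].$$
Liouville measure is a constant multiple of $ds\,da\,db$, since its density is continuous and is invariant under dilations, translations and the flow.

The centralizer of $g$ in $\Gamma$ is generated by the primitive element with the same oriented axis. If that element has length $l_0$, then $\{0\le s<l_0\}$ is a fundamental domain for the centralizer. Unfold the sum over the conjugacy class of $g$, and substitute $t=l+t'$ and $b'=e^tO^{-1}b$. The Jacobian cancels the factor $e^{(d-1)t}$. The probability of the class is therefore proportional to
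$$l_0\int\mathbf 1_{\{T-L\le l+t'\le T\}}\,\chi\big([0,a,e^{-l-t'}Ob'],\,[t',e^{-l-t'}O^{-1}a,b']\big)\,da\,db'\,dt'.$$
By the closing lemma, the integrand is supported in $|a|,|b'|,|t'|\le C\beta$. Without the indicator, the integral over this region converges as $l\to\infty$ to a positive constant, uniformly in $O$.

So, up to a common factor, the weight of $\gamma$ is $(1+o(1))l_0$ if $l\in[T-L+C\beta,T-C\beta]$. It is zero if $l\notin[T-L-C\beta,T+C\beta]$, and it is at most $(1+o(1))l_0$ in all cases. By the prime geodesic theorem, the primitive geodesics outside the first interval have relative weight $O(\beta)+o(1)$, and the non-primitive ones have relative weight $o(1)$. This proves the first claim.

The unfolded integrand does not depend on $s$, so $u=[s,0,0]$ is uniform along $\gamma$. The formula for $\phi_t$ gives (7.1), because $|a|\le C\beta$ and $|b|\le C\beta e^{-t}$. ∎

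**Lemma 7.2.** *For fixed $\beta$, the set $X=\gamma$ satisfies (5.2) under $\mathbb P_\beta$.*

**Proof.** Let $\#S\le k$, $r=\epsilon-\eta\rho$ and $\Lambda=\Lambda(S,r)$. Choose $N=N(k)$ such that $e^{-T\Lambda}\ge\epsilon^N$, and put $G=C_0L$ with $C_0$ large. We first show that for $G'\in\{G,L^3\}$,
$$\mathbb P_\beta\big(\operatorname{dist}(S,\gamma_u[G',T-G'])>r\big)=(1+o(1))e^{-T\Lambda}.\tag{7.2}$$

By (7.1), the two geodesics are within $\epsilon^2$ on this time interval. The indicator of the event in (7.2) thus lies between two $\epsilon^{-2}$-Lipschitz functions $\Psi_\pm$ of $\operatorname{dist}(S,\gamma_v[G',T-G'])$, each equal to $0$ below $r-2\epsilon^2$ and to $1$ above $r+2\epsilon^2$. Proposition 4.2 and Lemma 2.1 c) give $\mu(\Psi_\pm)=(1+o(1))e^{-T\Lambda}$.

Let $f_1,f_2$ be fixed Lipschitz functions on $SM$ with values in $[0,1]$. For $C_0$ large, two applications of Lemma 3.1 give
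$$\int f_1\,\Psi_\pm\,(f_2\circ\phi_t)\,d\mu=\mu(f_1)\mu(\Psi_\pm)\mu(f_2)+O(\epsilon^{N+1}),$$
uniformly in $t\in[T-L,T]$. The kernel $\chi$ is a uniform limit of linear combinations of products $f_1(v)f_2(w)$. Therefore
$$\int\Psi_\pm(v)\chi(v,\phi_tv)\,\mu(dv)=\big((\mu\otimes\mu)(\chi)+o(1)\big)\mu(\Psi_\pm).$$
The same holds with $1$ in place of $\Psi_\pm$, and (7.2) follows.

It remains to deal with the omitted arc. For integers $0\le j<L$, let $E_j$ be the event that $\gamma_u$ comes within distance $r$ of $S$, but only at times lying in $[(5j-2)G,(5j+2)G]$ modulo $l$. These events are disjoint. They are equally likely, because $u$ is uniform along $\gamma$. Each of them implies the event in (7.2) with $G'=L^3$. Hence
$$\mathbb P_\beta(E_0)\le(1+o(1))e^{-T\Lambda}/L.$$
The event in (7.2) with $G'=G$ contains $\{\operatorname{dist}(S,\gamma)>r\}$, and the difference is contained in $E_0$. This proves (5.2). ∎

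**Proof of Theorem 1.3.** By Lemma 7.2, Theorem 5.1 applies under $\mathbb P_\beta$. The variables in its conclusion are functions of $\gamma$ with values in $[0,1]$. By Lemma 7.1, passing to the uniform law changes their expectations by at most $C\beta+o(1)$. Let $\beta\to0$. The choice $f=1$ gives the first statement, and general $f$ gives the second. ∎

## 8 Applications

We close with two consequences of the results above.

**Example 1.** Let $M$ be a negatively curved surface of area $V$. Let $R_T$ be the radius of the largest open disc that misses $\gamma_v[0,T]$, so that $R_T\le\epsilon$ exactly when $\mathcal T_\epsilon\le T$. Solving $t_\epsilon(z)=T$ for $\epsilon$ gives
$$\epsilon=\frac V{2T}\Big(\log\frac{T^2}{\pi V}+z+o(1)\Big).$$
By Theorem 1.1,
$$\frac{2T}VR_T-\log\frac{T^2}{\pi V}$$
converges to the Gumbel law. This has the same form as the law of the largest inradius in a Poisson line tessellation, found by Chenavier and Hemsley [5]. On a hyperbolic surface, Theorem 1.3 gives the same limit for a uniformly chosen primitive closed geodesic of length at most $T$.

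**Example 2.** Let $A\subset M$ be compact with $m(A)>0$, and let $v$ have law $\mu$. Apply Theorem 5.1 with $f(x,\cdot)=\mathbf 1_A(x)$, and again with $A$ replaced by a closed neighbourhood. For small $\epsilon$, the two products bound the indicator of $\{A\cap U_0=\emptyset\}$ from above and from below on $\mathcal G$. Shrinking the neighbourhood, we find that $A$ is covered by time $t_\epsilon(z)$ with limiting probability $\exp(-e^{-z}m(A)/V)$. No regularity of $A$ is needed.
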